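# Amenable groups are uniformly stable in the rank metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an amenable group and $V$ a vector space over any field. Suppose that $f:G\to GL(V)$ satisfies $\operatorname{rk}(f(g)f(h)-f(gh))\le r$ for all $g,h$. We show that, after adding at most $8r$ dimensions, $f$ is within rank $19r$ of a representation. We deduce that a map from an abelian group to linear operators that is additive up to rank $r$ is within rank $95r$ of a homomorphism. This solves a problem of Kazhdan and Ziegler, which was open even for the group $\mathbb Z$, the field $\mathbb C$ and $r=2$. We also determine which amenable groups are stable without a change of dimension.

## 1. Introduction

Gowers and Hatami [GH] proved that an approximate representation of a finite group, in the normalized Hilbert–Schmidt norm, is close to a representation of nearly the same dimension. De Chiffre, Ozawa and Thom [DOT] extended this to amenable groups, and Becker and Chapman [BC] proved the analogue for permutations. We treat errors of small *rank*, over an arbitrary field. There are two problems here, one additive and one multiplicative.

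### Previous results

**The additive problem.** Let $G$ be an abelian group and $F$ a field. Kazhdan and Ziegler [KZ] define $R(G,r,F)\in[0,\infty]$ as the least $R$ with the following property. Every map $A$ from $G$ to the endomorphisms of an infinite-dimensional $F$-vector space with
$$\operatorname{rk}\big(A(g+h)-A(g)-A(h)\big)\le r\qquad(g,h\in G)$$
is uniformly within rank $R$ of a homomorphism. They leave open whether $R(\mathbb Z,2,\mathbb C)$ is finite. The known results are as follows.

* Kazhdan and Ziegler prove finiteness when $F=\mathbb F_p$ with $p\ge5$ and $G$ is an $\mathbb F_p$-vector space of countable dimension. They use the inverse theorem for the Gowers norms, and ask whether the bound can be made linear in $r$ and independent of the field. They also sketch the case $G=\mathbb Z$, $r=1$.
* For $G=\mathbb Z$ in characteristic zero, Draisma, Eggermont, Seynnaeve, Tairi and Ventura [DESTV] prove the bound $28r$ for diagonal matrices. Seynnaeve, Tairi and Vargas [STV] treat symmetric matrices with $r=1$.
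* For $G=\mathbb F_p^n$ and $F=\mathbb F_p$, Green and Peluse [GP, Proposition 1.2] recently obtained a bound linear in $r$, with a constant depending on $p$. Their proof uses the polynomial Freiman–Ruzsa theorem. They report a manuscript of Albinhassan, Kelbel, Mercuri and Michalewski in which the constant is independent of the odd prime $p$.

**The multiplicative problem.** Each fixed finite group is stable in the rank metric, with a constant depending on the group (Mallahi-Karai and Mohammadi Yekta; see [Ba, §2] and also [BBG]). Bachner [Ba, §2] points out that this does not give stability for the class of finite groups, and that "it is not even known whether $\mathbb Z$ is uniformly $F$-stable for any field $F$". He proves that nonabelian free groups are not uniformly stable, even when the dimension may change. So some hypothesis on the group is necessary.

### New results

Throughout, the field $F$ is arbitrary, groups are discrete, and vector spaces may be infinite-dimensional.

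**Theorem A.** *Let $G$ be amenable, let $r\ge0$ be an integer, and let $f:G\to GL(V)$ satisfy $\operatorname{rk}(f(g)f(h)-f(gh))\le r$ for all $g,h\in G$. Then there are a space $U$ with $\dim U\le 8r$ and a representation $\rho:G\to GL(V\oplus U)$ such that*
$$\operatorname{rk}\big(\rho(g)-f(g)\oplus 1_U\big)\le 19r\qquad\text{for all }g\in G.$$

**Theorem B.** *Let $G$ be abelian and let $A:G\to\operatorname{Hom}(W',W)$ satisfy $\operatorname{rk}(A(g+h)-A(g)-A(h))\le r$ for all $g,h$. Then there is a homomorphism $\chi:G\to\operatorname{Hom}(W',W)$ with $\operatorname{rk}(A(g)-\chi(g))\le95r$ for all $g$. In particular,*
$$R(G,r,F)\le 95r\quad\text{for every abelian group $G$ and every field $F$.}$$

A constant map of rank $r$ shows that $R(G,r,F)\ge r$, so Theorem B is optimal up to the constant.

Following [Ba], call $G$ *uniformly $F$-stable* if for every $\varepsilon>0$ there is $\delta>0$ with the following property. For all $n$, every $f:G\to GL_n(F)$ whose defects $f(g)f(h)-f(gh)$ have rank at most $\delta n$ is uniformly within rank $\varepsilon n$ of a representation $G\to GL_n(F)$.

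**Theorem C.** *An amenable group is uniformly $F$-stable if and only if its finite-dimensional irreducible $F$-representations have bounded dimension. If $b$ is such a bound and $\dim V<\infty$, then in Theorem A one can take $U=0$, with $27r+b-1$ in place of $19r$.*

Thus $\mathbb Z$ is uniformly stable over $\mathbb R$ and over every algebraically closed field, but not over $\mathbb Q$ or any finite field.

For finite groups there are also average-case versions, in the style of homomorphism testing.

**Theorem D.** *Let $G$ be finite and the spaces finite-dimensional. In Theorems A and B, let $r$ instead be the average rank of the defect over $(g,h)\in G^2$. Then the conclusions hold on average over $g$, with $16r$ in place of $19r$ and $80r$ in place of $95r$.*

We do not treat the analogues for tensors of higher order, which are also considered in [KZ]. Nor do we recover the part of [GP] in which the hypothesis holds only for a small proportion of pairs.

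### The idea

Gowers and Hatami let $f$ determine the dimension of the representation, by keeping the large singular values of the Fourier transform of $f$. This has a variational description. Up to conventions, they take a spectral subspace of $M^*M$, where
$$(Mu)(x)=\mathbb E_y\, f(x^{-1}y)u(y).$$
Such a subspace $S$ minimizes
$$\operatorname{tr}\big(P_S(1-M^*M)\big)-\lambda\dim S,$$
where $P_S$ is the orthogonal projection. This is an *energy minus a multiple of the dimension*. The largest minimizer is canonical, so translations act on it, and this action is the representation.

The rank metric has no spectral theorem, but the variational principle survives. We consider a space $Q$ with linear relations $\Gamma_x\subset Q\oplus V$ that approximately solve $u(x)=f(x^{-1}y)u(y)$, and we minimize four times a rank energy minus $\dim Q$. A semistability condition bounds this functional from below. An exchange inequality then makes a suitably chosen minimizer essentially unique, so that $G$ acts on $Q$.

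Lemma 2.2 below is the familiar Harder–Narasimhan argument for a space with many filtrations, as in Faltings and Wüstholz [FW]. All proofs are self-contained.

## 2. Medians of subspaces

Fix a left-invariant mean $\mathbb E_x$ on the bounded real functions on $G$. If $G$ is finite, this is the ordinary average. For infinite $G$ we never interchange two means.

For subspaces $A,B$ of a vector space, put
$$d(A,B)=\dim\frac{A+B}{A\cap B}=\dim\frac A{A\cap B}+\dim\frac B{A\cap B}.$$
This is a metric with values in $\{0,1,\dots,\infty\}$. Subspaces at finite distance are called *commensurable*. For every subspace $Y$,
$$d(A\cap Y,B\cap Y)+d(A+Y,B+Y)\le d(A,B).\tag{1}$$
Indeed, with $S=A\cap B$ and $S'=A+B$, the two terms are at most $\dim\frac{S'\cap Y}{S\cap Y}$ and $\dim\frac{S'+Y}{S+Y}$, and these add up to $\dim S'/S$. In particular, taking images under a linear map does not increase $d$. Also, for linear maps $u,u'$,
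$$d(uA,u'A)\le2\operatorname{rk}(u-u'),\tag{2}$$
because $u$ and $u'$ agree on $A\cap\ker(u-u')$.

Let $0<\theta<1$. A family $(K_x)_{x\in G}$ of subspaces of $Q$ of bounded dimension is **$\theta$-thin** if
$$\mathbb E_x\dim(K_x\cap C)\le\theta\dim C\quad\text{for all finite-dimensional }C\subset Q.$$
A family $(D_x)_{x\in G}$ of subspaces of bounded codimension is **$\theta$-thick** if
$$\mathbb E_x\operatorname{codim}(D_x+C)\le\theta\operatorname{codim}C\quad\text{for all finite-codimensional }C\subset Q.$$
Both conditions become stronger as $\theta$ decreases.

**Lemma 2.1.**

1. *Being $\theta$-thin is preserved by intersecting with a fixed subspace. Being $\theta$-thick is preserved by taking images in a fixed quotient. Both are preserved by the direct sum of two families.*
2. *If $(K_x)$ is $\frac12$-thin, then $\mathbb E_y\mathbb E_x\,d(K_x,K_y)\ge\mathbb E_x\dim K_x$. If $(D_x)$ is $\frac12$-thick, then $\mathbb E_y\mathbb E_x\,d(D_x,D_y)\ge\mathbb E_x\operatorname{codim}D_x$.*

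*Proof.* In part 1, only direct sums need an argument. For $C\subset Q\oplus\widetilde Q$, let $C_1=C\cap Q$ and let $C_2$ be the projection of $C$ to $\widetilde Q$. The dimensions of $C_1$ and $C_2$ add up to that of $C$. Likewise, their codimensions in $Q$ and $\widetilde Q$ add up to that of $C$. Now take means in
$$\dim\big((K_x\oplus\widetilde K_x)\cap C\big)\le\dim(K_x\cap C_1)+\dim(\widetilde K_x\cap C_2),$$
$$\operatorname{codim}\big((D_x\oplus\widetilde D_x)+C\big)\le\operatorname{codim}(D_x+C_1)+\operatorname{codim}(\widetilde D_x+C_2).$$

For part 2, fix $y$ and use the definitions with $C=K_y$ and $C=D_y$ in the identities
$$d(K_x,K_y)=\dim K_x+\dim K_y-2\dim(K_x\cap K_y),$$
$$d(D_x,D_y)=\operatorname{codim}D_x+\operatorname{codim}D_y-2\operatorname{codim}(D_x+D_y).\qquad\square$$

**Lemma 2.2.** *Let $(A_x)_{x\in G}$ be subspaces of $P$ with $\sup_{x,y}d(A_x,A_y)<\infty$. On the subspaces commensurable with them, the function*
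$$\Psi(C)=\mathbb E_x\Big[\theta\dim\frac C{C\cap A_x}+(1-\theta)\dim\frac{A_x}{C\cap A_x}\Big]$$
*has a minimizer $Z$ that contains all other minimizers. The family $(A_x+Z)/Z$ is $\theta$-thin in $P/Z$, and the family $A_x\cap Z$ is $(1-\theta)$-thick in $Z$.*

We call $Z$ the **$\theta$-median** of $(A_x)$.

*Proof.* For $C\subset C'$ in the commensurability class,
$$\Psi(C')-\Psi(C)=\theta\dim\frac{C'}C-\mathbb E_x\dim\frac{A_x\cap C'}{A_x\cap C}.\tag{3}$$
For arbitrary $C,C'$ in the class, $\frac{A_x\cap C}{A_x\cap C\cap C'}$ embeds in $\frac{A_x\cap(C+C')}{A_x\cap C'}$. Hence (3) gives
$$\Psi(C+C')+\Psi(C\cap C')\le\Psi(C)+\Psi(C').$$
Let $\mathcal S_\eta=\{C:\Psi(C)\le\inf\Psi+\eta\}$. It follows that if $C,C'\in\mathcal S_\eta$, then $C+C'\in\mathcal S_{2\eta}$.

The relative dimension $h(C)=\dim\frac C{C\cap A_1}-\dim\frac{A_1}{C\cap A_1}$ is integer-valued, strictly increasing under inclusion, and bounded on $\mathcal S_1$. So there is $\eta_0>0$ such that $\max_{\mathcal S_\eta}h$ has the same value $h_0$ for all $0<\eta\le2\eta_0$.

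Choose $Z\in\mathcal S_{\eta_0}$ with $h(Z)=h_0$. Every $C\in\mathcal S_{\eta_0}$ satisfies $h(Z+C)\le h_0$, and so $C\subset Z$. For each $0<\eta\le\eta_0$, some $C\in\mathcal S_\eta$ has $h(C)=h_0$, and this $C$ must equal $Z$. Thus $Z$ is a minimizer and contains all minimizers.

If $C\supset Z$ and $\dim C/Z<\infty$, then $\frac{(A_x+Z)\cap C}Z\cong\frac{A_x\cap C}{A_x\cap Z}$. By (3), this has mean dimension at most $\theta\dim C/Z$. If $C\subset Z$ and $\dim Z/C<\infty$, then
$$\dim\frac Z{(A_x\cap Z)+C}=\dim\frac ZC-\dim\frac{A_x\cap Z}{A_x\cap C}.$$
By (3), this has mean at most $(1-\theta)\dim Z/C$. $\square$

**Corollary 2.3.** *Let $G$ act linearly on $P$, and let $A\subset P$ satisfy $\sup_gd(gA,A)<\infty$. Then there is an invariant subspace $Z$ with $d(Z,A)\le\mathbb E_g\,d(gA,A)$.*

*Proof.* Let $Z$ be the $\frac12$-median of $(xA)_x$. The function $\Psi(C)=\frac12\mathbb E_x\,d(C,xA)$ is $G$-invariant, so its largest minimizer $Z$ is invariant. Hence $d(Z,A)=2\Psi(Z)\le2\Psi(A)$. $\square$

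For arbitrary groups, a statement of this kind with a superexponential bound is proved in [KP].

## 3. Models

### Linear relations

A linear map is *Fredholm* if its kernel and cokernel are finite-dimensional. Its index is $\operatorname{ind}=\dim\ker-\dim\operatorname{coker}$. Recall that if two of $u,v,vu$ are Fredholm, then so is the third, and $\operatorname{ind}vu=\operatorname{ind}v+\operatorname{ind}u$.

A *relation* is a subspace $\Gamma\subset Q\oplus V$. Put
$$K=\{q:(q,0)\in\Gamma\},\qquad L=\{v:(0,v)\in\Gamma\},\qquad D=\operatorname{pr}_Q\Gamma,$$
$$k=\dim K,\qquad l=\dim L,\qquad c=\operatorname{codim}_QD,\qquad j=\operatorname{codim}_V\operatorname{pr}_V\Gamma.$$
We call $K$ the *kernel* and $D$ the *domain*. The relation is *Fredholm* if $k,l,c,j$ are finite. Its projections to $V$ and to $Q$ then have indices
$$\alpha(\Gamma)=k-j,\qquad\beta(\Gamma)=l-c,$$
and we set
$$i(\Gamma)=\alpha(\Gamma)-\beta(\Gamma)=k+c-l-j.$$
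In finite dimensions, $\alpha=\dim\Gamma-\dim V$, $\beta=\dim\Gamma-\dim Q$ and $i=\dim Q-\dim V$.

All these numbers are unchanged by $GL(Q)\times GL(V)$. Passing to a subspace of codimension $m$ in $\Gamma$ lowers both $\alpha$ and $\beta$ by $m$. Hence commensurable Fredholm relations $\Gamma,\Gamma'$ have the same $i$, and
$$\alpha(\Gamma)=\alpha(\Gamma')\quad\Longrightarrow\quad\dim\frac\Gamma{\Gamma\cap\Gamma'}=\tfrac12d(\Gamma,\Gamma').\tag{4}$$

For a linear map $p:Q'\to Q$ and $\Gamma'\subset Q'\oplus V$, write $p\Gamma'$ for $(p\oplus1)\Gamma'$. Suppose that $\Gamma'$ and $\Gamma$ are Fredholm and $p\Gamma'\subset\Gamma$. Let $p_*:\Gamma'\to\Gamma$ be the induced map. We have $\operatorname{pr}_Vp_*=\operatorname{pr}_V$ and $\operatorname{pr}_Qp_*=p\operatorname{pr}_{Q'}$. So $p_*$ and $p$ are Fredholm, with
$$\operatorname{ind}p_*=\alpha(\Gamma')-\alpha(\Gamma),\qquad\operatorname{ind}p=i(\Gamma')-i(\Gamma).\tag{5}$$

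### The functional

Until the end of Section 4, fix $f:G\to GL(V)$ and $r$ as in Theorem A or in its average version. On any space $Q\oplus V$, put
$$T_{xy}=1_Q\oplus f(x^{-1}y).$$
Note that $T_{gx,gy}=T_{xy}$.

A **model** $\Gamma$ consists of a space $Q$ and Fredholm relations $\Gamma_x\subset Q\oplus V$, for $x\in G$. We require the associated numbers $k_x,l_x,c_x,j_x$ and the distances
$$e_{xy}=d(\Gamma_x,T_{xy}\Gamma_y)$$
to be bounded. We write $\bar k,\bar l,\bar c,\bar j$ for the means of the first four. Since $e_{xy}<\infty$, the integer $i(\Gamma_x)$ does not depend on $x$, and we call it $i(\Gamma)$. Define the energy, the functional and the degree by
$$e(\Gamma)=\mathbb E_y\mathbb E_x\,e_{xy},\qquad\Phi(\Gamma)=4e(\Gamma)-i(\Gamma),\qquad\deg\Gamma=\mathbb E_x\big[\alpha(\Gamma_x)+\beta(\Gamma_x)\big].$$

A model is **$\theta$-reduced** if its kernels $(K_x)$ are $\theta$-thin and its domains $(D_x)$ are $\theta$-thick. **Reduced** means $\frac12$-reduced. A **morphism** $p:\Gamma'\to\Gamma$ is a linear map $p:Q'\to Q$ with $p\Gamma'_x\subset\Gamma_x$ for all $x$.

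Let $\Phi_0$ be the infimum of $\Phi$ over all reduced models.

**Lemma 3.1.** *Every reduced model satisfies*
$$\bar k\le e,\qquad\bar c\le e,\qquad 2e+\bar l+\bar j\le\Phi,\qquad i\le\Phi,\qquad|\deg|\le\Phi.$$
*Moreover, $0\le\Phi_0\le8r$.*

*Proof.* By (1), both $d(K_x,K_y)$ and $d(D_x,D_y)$ are at most $e_{xy}$. Lemma 2.1 gives $\bar k,\bar c\le e$. Therefore
$$\Phi=4e-\bar k-\bar c+\bar l+\bar j\ \ge\ 2e+\bar l+\bar j\ \ge\ \bar k+\bar c+\bar l+\bar j.$$
This proves the stated inequalities and $\Phi_0\ge0$.

Now take $Q=V$ and let $\Gamma_x$ be the graph of $f(x^{-1})$. This is a reduced model with $i=0$. By (2),
$$e_{xy}\le2\operatorname{rk}\big(f(x^{-1}y)f(y^{-1})-f(x^{-1})\big).$$
Hence $e\le2r$. This also holds in the average version, because $(x^{-1}y,y^{-1})$ is then uniformly distributed on $G^2$. $\square$

### Near-minimizers are reduced with room to spare

**Lemma 3.2.** *A reduced model $\Gamma$ with $\Phi(\Gamma)<\Phi_0+\frac13$ is $\frac13$-reduced.*

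*Proof.* **Kernels.** Let $C$ be the $\frac13$-median of $(K_x)$. It is finite-dimensional, and comparing it with $0$ in (3) gives
$$\mathbb E_x\dim(K_x\cap C)\ge\tfrac13\dim C.$$
Let $\Gamma'_x$ be the image of $\Gamma_x$ in $(Q/C)\oplus V$. The kernels $(K_x+C)/C$ are $\frac13$-thin by Lemma 2.2. The domains $(D_x+C)/C$ are $\frac12$-thick by Lemma 2.1. So $\Gamma'$ is a reduced model, and $i(\Gamma')=i(\Gamma)-\dim C$ by (5).

Apply (1) with $Y=C\oplus0$, and then Lemma 2.1:
$$e(\Gamma)-e(\Gamma')\ge\mathbb E_y\mathbb E_x\,d(K_x\cap C,K_y\cap C)\ge\mathbb E_x\dim(K_x\cap C)\ge\tfrac13\dim C.$$
Thus $\Phi_0\le\Phi(\Gamma')\le\Phi(\Gamma)-\frac13\dim C$. This forces $C=0$, so $(K_x)$ is $\frac13$-thin.

**Domains.** Now let $C$ be the $\frac23$-median of $(D_x)$. It has finite codimension, and comparing it with $Q$ in (3) gives
$$\mathbb E_x\operatorname{codim}(D_x+C)\ge\tfrac13\operatorname{codim}C.$$
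Let $\Gamma'_x=\Gamma_x\cap(C\oplus V)$. The domains $D_x\cap C$ are $\frac13$-thick in $C$, and the kernels $K_x\cap C$ are $\frac12$-thin. So $\Gamma'$ is a reduced model on $C$, and $i(\Gamma')=i(\Gamma)-\operatorname{codim}C$.

Apply (1) with $Y=C\oplus V$, and then Lemma 2.1 in $Q/C$:
$$e(\Gamma)-e(\Gamma')\ge\mathbb E_y\mathbb E_x\,d(D_x+C,D_y+C)\ge\tfrac13\operatorname{codim}C.$$
As before, this forces $C=Q$, so $(D_x)$ is $\frac13$-thick. $\square$

### The exchange inequality

The next lemma is the central step. It supplies substitutes for the intersection and the sum of two models, although the models live on unrelated spaces.

**Lemma 3.3.** *For reduced models $\Gamma$ and $\widetilde\Gamma$, there are reduced models $\Pi$ and $\Sigma$, and morphisms $\Pi\to\Gamma$ and $\Pi\to\widetilde\Gamma$, such that*
$$\Phi(\Pi)+\Phi(\Sigma)\le\Phi(\Gamma)+\Phi(\widetilde\Gamma).$$

*Proof.* Put $P=Q\oplus\widetilde Q$ and $\Omega_x=\Gamma_x\oplus\widetilde\Gamma_x\subset P\oplus V^2$. Let $T_{xy}$ act by $f(x^{-1}y)$ on both copies of $V$, so that
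$$d(\Omega_x,T_{xy}\Omega_y)=e_{xy}+\tilde e_{xy}.$$
Let $V_\Delta\subset V^2$ be the diagonal, and put
$$\Delta_x=\operatorname{pr}_P\big(\Omega_x\cap(P\oplus V_\Delta)\big).$$
Replacing $\Omega_x$ by $T_{xy}\Omega_y$ in this formula gives $\Delta_y$. Hence $d(\Delta_x,\Delta_y)$ is bounded, by (1).

Let $Z\subset P$ be the $\frac12$-median of $(\Delta_x)$, and let $Y=Z\oplus V_\Delta$. The subspace $Y$ is invariant under every $T_{xy}$. Identify $Y$ with $Z\oplus V$. Identify the quotient by $Y$ with $(P/Z)\oplus V$, using $(v,\tilde v)\mapsto v-\tilde v$. Define
$$\Pi_x=\Omega_x\cap Y\subset Z\oplus V,\qquad\Sigma_x=(\Omega_x+Y)/Y\subset(P/Z)\oplus V.$$
Their kernels and domains are as follows.

| | kernel | domain |
|---|---|---|
| $\Pi_x$ | $(K_x\oplus\widetilde K_x)\cap Z$ | $\Delta_x\cap Z$ |
| $\Sigma_x$ | $(\Delta_x+Z)/Z$ | $((D_x\oplus\widetilde D_x)+Z)/Z$ |

Both families of kernels are $\frac12$-thin, and both families of domains are $\frac12$-thick. For the two entries involving $\Delta_x$ this is Lemma 2.2, and for the other two it is Lemma 2.1.

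The exact sequence $0\to\Pi_x\to\Omega_x\to\Sigma_x\to0$ maps by projection to each of
$$0\to V\to V^2\to V\to0\qquad\text{and}\qquad0\to Z\to P\to P/Z\to0.$$
Apply the snake lemma to both diagrams. In each six-term sequence, the two terms belonging to $\Omega_x$ have bounded dimension. So do $\ker(\Sigma_x\to V)$ in the first sequence and $\operatorname{coker}(\Pi_x\to Z)$ in the second, by the table. Hence all terms have bounded dimension, and $\alpha$ and $\beta$ are additive. In particular,
$$i(\Pi_x)+i(\Sigma_x)=i(\Gamma)+i(\widetilde\Gamma).$$
Finally, (1) gives
$$d(\Pi_x,T_{xy}\Pi_y)+d(\Sigma_x,T_{xy}\Sigma_y)\le e_{xy}+\tilde e_{xy}.$$
So $\Pi$ and $\Sigma$ are reduced models satisfying the required inequality. The morphisms are the coordinate projections $Z\to Q$ and $Z\to\widetilde Q$. $\square$

### The degree detects isomorphisms

**Lemma 3.4.** *Let $p:\Gamma'\to\Gamma$ be a morphism of $\frac13$-reduced models with $\deg\Gamma-\deg\Gamma'<\frac13$. Then $p$ is bijective, the function $x\mapsto d(p\Gamma'_x,\Gamma_x)$ is bounded, and*
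$$\mathbb E_x\,d(p\Gamma'_x,\Gamma_x)=\tfrac12(\deg\Gamma-\deg\Gamma').$$

*Proof.* Let $p_x:\Gamma'_x\to\Gamma_x$ be the induced map. Since $\alpha+\beta=2\alpha-i$, (5) gives
$$\deg\Gamma-\deg\Gamma'=\operatorname{ind}p-2\,\mathbb E_x\operatorname{ind}p_x.\tag{6}$$
Put $a=\dim\ker p$ and $b=\operatorname{codim}\operatorname{im}p$, both of which are finite.

The kernel of $p_x$ is $K'_x\cap\ker p$, whose mean dimension is at most $a/3$. The cokernel of $p_x$ maps onto $(D_x+\operatorname{im}p)/\operatorname{im}p$. That space has dimension $b-\operatorname{codim}(D_x+\operatorname{im}p)$, whose mean is at least $2b/3$. Therefore
$$\deg\Gamma-\deg\Gamma'\ge a-b-2\Big(\frac a3-\frac{2b}3\Big)=\frac{a+b}3.$$
So $a=b=0$. Now $d(p\Gamma'_x,\Gamma_x)=-\operatorname{ind}p_x$, and the remaining claims follow from (5) and (6). $\square$

## 4. Constructing the representation

**Proposition 4.1.** *For $0<\varepsilon<\frac1{10}$, there are a reduced model $\Gamma$ with $\Phi(\Gamma)\le8r+\varepsilon$ and a representation $\sigma:G\to GL(Q)$ such that*
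$$\mathbb E_x\,d(\sigma(g)\Gamma_x,\Gamma_{gx})\le\varepsilon\qquad\text{for every }g\in G.\tag{7}$$
*For each $g$, the function being averaged is bounded.*

*Proof.* **Choice of the model.** For $0<\delta\le1$, let $m(\delta)$ be the infimum of the degree over reduced models with $\Phi\le\Phi_0+\delta$. This function is monotone, and it is bounded by Lemma 3.1. So it has a finite limit at $0$. Choose $0<\delta\le\varepsilon$ with $m(\delta)-m(2\delta)\le\varepsilon/2$. Then choose a reduced model $\Gamma$ with
$$\Phi(\Gamma)\le\Phi_0+\delta,\qquad\deg\Gamma\le m(\delta)+\varepsilon/2\le m(2\delta)+\varepsilon.$$

**The operators.** Fix $g$ and put $\widetilde\Gamma_x=\Gamma_{gx}$. The mean is left-invariant and $T_{gx,gy}=T_{xy}$. So $\widetilde\Gamma$ is a reduced model with the same $\Phi$ and the same degree as $\Gamma$.

Apply Lemma 3.3, obtaining $\Pi$, $\Sigma$ and morphisms $p:\Pi\to\Gamma$ and $\tilde p:\Pi\to\widetilde\Gamma$. Since $\Phi(\Sigma)\ge\Phi_0$, we have $\Phi(\Pi)\le\Phi_0+2\delta$. Hence $\deg\Gamma-\deg\Pi\le\varepsilon$. By Lemma 3.2, the models $\Gamma,\widetilde\Gamma,\Pi$ are $\frac13$-reduced. By Lemma 3.4, $p$ and $\tilde p$ are bijective, and
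$$\mathbb E_x\,d(p\Pi_x,\Gamma_x)\le\varepsilon/2,\qquad\mathbb E_x\,d(\tilde p\Pi_x,\Gamma_{gx})\le\varepsilon/2.$$
Thus $\sigma(g)=\tilde pp^{-1}\in GL(Q)$ satisfies (7).

**Exact multiplicativity.** Fix $g,h$. Put $u=\sigma(gh)^{-1}\sigma(g)\sigma(h)$ and $w_x=d(u\Gamma_x,\Gamma_x)$. Then
$$w_x\le d(\sigma(h)\Gamma_x,\Gamma_{hx})+d(\sigma(g)\Gamma_{hx},\Gamma_{ghx})+d(\Gamma_{ghx},\sigma(gh)\Gamma_x).$$
So $w_x$ is bounded and $\mathbb E_xw_x\le3\varepsilon$.

Let $s=u-1$. If $(q,v)\in\Gamma_x\cap u^{-1}\Gamma_x$, then $(sq,0)\in\Gamma_x$. Hence $s$ maps a subspace of codimension at most $w_x$ in $D_x$ into $K_x$. In particular $s$ has finite rank, and
$$\operatorname{rk}s-\operatorname{codim}(D_x+\ker s)=\dim sD_x\le\dim(K_x\cap\operatorname{im}s)+w_x.$$
Take means and use that $\Gamma$ is $\frac13$-reduced. This gives $\frac23\operatorname{rk}s\le\frac13\operatorname{rk}s+3\varepsilon$. So $\operatorname{rk}s\le9\varepsilon<1$, and $u=1$. $\square$

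It remains to compare $\sigma$ with $f$. Write $H_g=\sigma(g)\oplus f(g)\in GL(Q\oplus V)$.

**Lemma 4.2.** *Let $B\subset Q\oplus V$ be a Fredholm relation with associated numbers $k,l,c,j$. There are a space $U$ of dimension $\max(0,i(B))$ and a representation $\rho$ on $V\oplus U$ such that, for all $g$,*
$$\operatorname{rk}\big(\rho(g)-f(g)\oplus1_U\big)\le\tfrac12d(H_gB,B)+2k+c+2l+j.$$

*Proof.* Choose a complement $Q_0$ of $K$ in $D$, and a linear map $\tau:Q_0\to V$ whose graph lies in $B$. Then
$$B=\{(q+\kappa,\ \tau q+\lambda):q\in Q_0,\ \kappa\in K,\ \lambda\in L\}.$$
If $\tau q\in L$, then $q\in K\cap Q_0=0$. So $\tau$ is injective and $\operatorname{pr}_VB=\tau Q_0\oplus L$. Thus $Q_0$ has codimension $k+c$ in $Q$, and $\tau Q_0$ has codimension $l+j$ in $V$.

Add spaces $U'$ to $Q$ and $U$ to $V$ so that both codimensions become $\max(k+c,l+j)$. Extend $\tau$ to an isomorphism $Q\oplus U'\to V\oplus U$, and put
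$$\rho(g)=\tau(\sigma(g)\oplus1_{U'})\tau^{-1}.$$

Fix $g$. We may assume that $d(H_gB,B)$ is finite. By (4), the vectors $q\in Q_0$ with $H_g(q,\tau q)\in B$ form a subspace of codimension at most $\frac12d(H_gB,B)$ in $Q_0$. For such $q$, the description of $B$ gives
$$\rho(g)\tau q-f(g)\tau q\in\tau K+L.$$
The rank in question is therefore at most $\max(k+c,l+j)+\frac12d(H_gB,B)+k+l$. $\square$

**Proof of Theorem A.** Take $\Gamma$ and $\sigma$ from Proposition 4.1, and put $B_x=(1\oplus f(x))\Gamma_x$. This relation has the same associated numbers as $\Gamma_x$. The hypothesis on $f$ and (2) give
$$d(B_x,B_y)\le e_{xy}+2r,\qquad d(H_gB_x,B_{gx})\le d(\sigma(g)\Gamma_x,\Gamma_{gx})+2r.$$
For all $g,x,y$,
$$d(H_gB_y,B_y)\le d(B_y,B_x)+d(H_gB_x,B_{gx})+d(B_{gx},B_y).$$
Write $e_y=\mathbb E_xe_{xy}$. Taking the mean over $x$, we obtain
$$\tfrac12d(H_gB_y,B_y)\le e_y+3r+\varepsilon/2\qquad\text{for all }g,y.\tag{8}$$
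By Lemma 3.1,
$$\mathbb E_y\big[e_y+2k_y+c_y+2l_y+j_y\big]\le4e+2\bar l+2\bar j\le2\Phi(\Gamma)\le16r+2\varepsilon.$$
Choose $y$ for which the bracket is at most $16r+3\varepsilon$, and apply Lemma 4.2 to $B_y$. By (8), for every $g$,
$$\operatorname{rk}\big(\rho(g)-f(g)\oplus1_U\big)\le19r+\tfrac72\varepsilon<19r+1.$$
Also $\dim U\le\Phi(\Gamma)<8r+1$. Since ranks, dimensions and $r$ are integers, the theorem follows. $\square$

**Proof of the multiplicative part of Theorem D.** Take $\varepsilon<1/(10|G|^2)$. Then (7) forces $\sigma(g)\Gamma_x=\Gamma_{gx}$ for all $g,x$. So $k_x,l_x,c_x,j_x$ are constant. With $B=\Gamma_1$ we have $e_{xy}=d(B,H_{x^{-1}y}B)$. Lemmas 4.2 and 3.1 now give
$$\mathbb E_g\operatorname{rk}\big(\rho(g)-f(g)\oplus1_U\big)\le\tfrac12e+2\bar k+\bar c+2\bar l+\bar j\le2\Phi(\Gamma)\le16r+2\varepsilon,$$
and $\dim U\le8r+\varepsilon$. Both left-hand sides, and $r$ itself, lie in $|G|^{-2}\mathbb Z$. So the terms in $\varepsilon$ can be dropped. $\square$

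## 5. The Kazhdan–Ziegler problem

We apply Theorem A to block unipotent matrices. The representation it produces need not have the same block form, and we use commutativity to repair this.

**Lemma 5.1.** *Let $M$ be finite-dimensional. Let $b'_g:N'\to M$ and $b_g:M\to N$ be families of linear maps with $b_gb'_h=b_hb'_g$ for all $g,h$. Then there are subspaces $C\subset N$ and $D\subset N'$ such that*
$$\dim C+\operatorname{codim}D\le\dim M\qquad\text{and}\qquad b_gb'_hD\subset C\ \text{ for all }g,h.$$

*Proof.* We use induction on $\dim M$. If all the maps vanish, take $C=0$ and $D=N'$. Otherwise fix $g$ such that $b_g$ and $b'_g$ are not both zero.

Suppose that $\operatorname{rk}b_g\le\operatorname{rk}b'_g$. Every $b_h$ maps $\operatorname{im}b'_g$ into $\operatorname{im}b_g$. So the families induce maps
$$N'\to M/\operatorname{im}b'_g\to N/\operatorname{im}b_g.$$
Apply the induction hypothesis to these, and take the preimage in $N$ of the resulting $C$. The dimension of $M$ fell by $\operatorname{rk}b'_g>0$, while taking the preimage adds only $\operatorname{rk}b_g$ to $\dim C$.

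Suppose instead that $\operatorname{rk}b'_g<\operatorname{rk}b_g$. Every $b'_h$ maps $\ker b'_g$ into $\ker b_g$. Apply the induction hypothesis to the restrictions
$$\ker b'_g\to\ker b_g\to N.$$
The dimension of $M$ fell by $\operatorname{rk}b_g>0$, while regarding $D$ as a subspace of $N'$ adds only $\operatorname{rk}b'_g$ to its codimension. $\square$

**Proof of Theorem B and of the additive part of Theorem D.** Abelian groups are amenable. On $V=W\oplus W'$ define
$$f(g)=\begin{pmatrix}1&A(g)\\0&1\end{pmatrix}.$$
The multiplicative defect of $f$ has the same rank as the additive defect of $A$. Let $\rho$ be the representation on $X=V\oplus U$ given by Theorem A or by its average version. Put
$$a_g=\rho(g)-1,\qquad s_g=\operatorname{rk}\big(\rho(g)-f(g)\oplus1_U\big),\qquad s=\mathbb E_gs_g.$$
We shall construct a homomorphism $\chi$ with
$$\operatorname{rk}(A(g)-\chi(g))\le s_g+4s\qquad\text{for all }g.\tag{9}$$
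This gives both the uniform bound $95r$ and the average bound $80r$. We use that $f(g)\oplus1_U$ acts trivially on $W$ and on $X/W$.

**Step 1.** Let $G$ act on $W\oplus X$ by $1\oplus\rho$, and let $R=\{(w,w):w\in W\}$. Then $d(gR,R)\le2s_g$. Corollary 2.3 gives an invariant subspace $Z$ with $d(Z,R)\le2s$. Put
$$W_0=\{w\in W:(w,w)\in Z\},\qquad C_0=\{v\in X:(0,v)\in Z\}.$$
We have $\dim W/W_0=\dim R/(R\cap Z)$ and $\dim C_0\le\dim Z/(R\cap Z)$. Together with the invariance of $Z$, this gives
$$a_gW_0\subset C_0,\qquad\dim W/W_0+\dim C_0\le2s.\tag{10}$$

**Step 2.** Let $G$ act on $X\oplus(X/W)$ by $\rho\oplus1$, and let $R'=\{(v,v+W):v\in X\}$. Again $d(gR',R')\le2s_g$, so there is an invariant subspace $Z'$ with $d(Z',R')\le2s$. Put
$$D_0=\operatorname{pr}_XZ',\qquad W_1=W+\{v\in X:(v,0)\in Z'\}.$$
We have $\operatorname{codim}D_0\le\dim R'/(R'\cap Z')$ and $\dim W_1/W\le\dim Z'/(R'\cap Z')$. Together with the invariance of $Z'$, this gives
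$$a_gD_0\subset W_1,\qquad\operatorname{codim}D_0+\dim W_1/W\le2s.\tag{11}$$

**Step 3.** Let $M=W_1/W_0$. By (10) and (11), $a_g$ induces maps
$$b'_g:D_0\to M\qquad\text{and}\qquad b_g:M\to X/C_0.$$
The operators $a_g$ commute, so $b_gb'_h=b_hb'_g$. Lemma 5.1 gives subspaces $C\supset C_0$ and $D\subset D_0$ of $X$ such that $a_ga_hD\subset C$ for all $g,h$, and
$$\dim C+\operatorname{codim}_XD\le\dim C_0+\operatorname{codim}_XD_0+\dim M\le4s.$$

Choose projections $\pi,\pi'$ of $X$ with $\ker\pi=C$ and $\operatorname{im}\pi'=D$. Since $a_{g+h}=a_g+a_h+a_ga_h$, the map $g\mapsto\pi a_g\pi'$ is additive. Moreover, $\operatorname{rk}(\pi a_g\pi'-a_g)\le4s$.

Let $\chi(g)$ be the block of $\pi a_g\pi'$ that maps $W'$ to $W$. The corresponding block of $a_g$ differs from $A(g)$ by rank at most $s_g$. This proves (9). $\square$

## 6. Stability in the same dimension

**Proof of Theorem C.** Suppose first that the finite-dimensional irreducible representations have dimension at most $b$. Let $\dim V=n$, and take $\rho$ on $V\oplus U$ from Theorem A. A composition series contains an invariant subspace $S$ with $n-b<\dim S\le n$. Then $S\cap V$ has codimension at most $8r+b-1$ in $V$.

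Choose a linear injection $S\to V$ that is the identity on $S\cap V$. Transport $\rho|_S$ along it, and let $G$ act trivially on a complement of the image. This defines a representation $\rho'$ on $V$.

If $v\in S\cap V$ and $\rho(g)v=f(g)v$, then this common value lies in $S\cap V$, and so $\rho'(g)v=f(g)v$. Hence
$$\operatorname{rk}(\rho'(g)-f(g))\le27r+b-1.$$
For $r\ge1$ this is at most $(26+b)r$, and for $r=0$ the map $f$ is already a representation. So $G$ is uniformly $F$-stable.

For the converse we use the compression example of Gowers and Hatami. Let $\sigma$ be an irreducible representation on a space $X$ of dimension $n+1$, and let $V\subset X$ be a hyperplane. The subspace $V_g=V\cap\sigma(g)^{-1}V$ has codimension at most $1$ in $V$. Extend $\sigma(g)|_{V_g}$ to an element $f(g)\in GL(V)$. Then $f(g)f(h)=f(gh)$ on $V_h\cap V_{gh}$, so every defect of $f$ has rank at most $2$.

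Let $\rho$ be a representation on $V$ with $\operatorname{rk}(\rho(g)-f(g))\le t$ for all $g$. Under $\rho\oplus\sigma$, the subspace $R=\{(v,v):v\in V\}\subset V\oplus X$ satisfies $d(gR,R)\le2t+2$. By Corollary 2.3, some invariant subspace $Z$ has $d(Z,R)\le2t+2$. By irreducibility there are two cases.

* If $Z\supset0\oplus X$, then $d(Z,R)\ge n+1$.
* If $Z\cap(0\oplus X)=0$, then $\dim Z\le n$. The projection of $Z$ to $X$ is then a proper invariant subspace, so it is zero. Hence $Z\cap R=0$ and $d(Z,R)\ge n$.

In both cases $t\ge n/2-1$. If $n$ can be arbitrarily large, then $G$ is not uniformly $F$-stable. $\square$

The finite-dimensional irreducible representations of $\mathbb Z$ are the modules $F[z]/(\varphi)$, with $\varphi$ irreducible and $\varphi(0)\ne0$. This gives the statements about $\mathbb Z$ that follow Theorem C.
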